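\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{question}[subsubsection]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
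\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\sgn}{sgn}

\title{Reznikov's theorem for $p$-adic local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth variety over an algebraically closed field $k$. When $X$ is projective and $k=\C$, Reznikov proved Bloch's conjecture that the Chern--Simons classes of a complex local system on $X$ are torsion in degrees greater than one. We prove the corresponding statement for the characteristic classes of $p$-adic \'etale local systems studied by Pan and Petrov. It holds for every rank, every prime $p$, and in every characteristic, provided that $X$ is proper if $p=\operatorname{char}k$. We show by example that this proviso is necessary.

The proof combines a rigidity property of the classes with the theory of weights.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
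\tableofcontents

\section{Introduction}

Let $X$ be a connected scheme and $p$ a prime. A $\Z_p$-local system of rank $n$ on $X$ is a continuous representation $\rho:\pi_1(X)\to\GL_n(\Z_p)$ of the \'etale fundamental group. By a theorem of Lazard, the continuous cohomology $H^*(\GL_n(\Z_p),\Q_p)$ is an exterior algebra on classes of degrees $1,3,\dots,2n-1$. Pulling them back gives characteristic classes
\[
\ell_i(\rho)\in H^{2i-1}(X,\Q_p).
\]
The first of these is $\log\det\rho$. Pan and Petrov \cite{PP} study the $\ell_i$ as $p$-adic counterparts of the Chern--Simons classes of flat bundles. Over $p$-adic fields they are often non-zero, and they carry Hodge-theoretic information.

In this paper we determine what happens over algebraically closed fields, where one expects the classes with $i\geq2$ to vanish on smooth varieties.

\subsection{Main results}
The model is the following theorem, conjectured by Bloch \cite{Bloch}.

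\begin{theorem}[Reznikov \cite{Reznikov}]\label{thm:reznikov}
Let $X$ be a smooth projective complex variety and $\rho:\pi_1(X(\C))\to\GL_n(\C)$ a representation. For $i\geq2$, the Cheeger--Chern--Simons class $\widehat c_i(\rho)\in H^{2i-1}(X(\C),\C/\Z)$ is torsion.
\end{theorem}

To the best of our knowledge, the $p$-adic version was previously known only in characteristic zero and for $p$ large compared with $n$, by the work of Pan and Petrov. We remove both restrictions. We also allow coefficients in any finite extension $E$ of $\Q_p$; see Definition \ref{def:classes} for the classes in this generality.

\begin{thmx}\label{thm:main}
Let $k$ be an algebraically closed field and $X$ a smooth connected variety over $k$. If $\operatorname{char}k=p$, assume that $X$ is proper. Let $E/\Q_p$ be finite and let $\rho:\pi_1(X)\to\GL_n(E)$ be continuous. Then
\[
\ell_i(\rho)=0\quad\text{in }H^{2i-1}(X,E)\qquad\text{for all }i\geq2.
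\]
\end{thmx}

Nothing is assumed about the ramification or semisimplicity of $\rho$, and neither $X$ nor $\rho$ is required to lift to characteristic zero. For a $\Z_p$-local system, the theorem says that $H^m(\GL_n(\Z_p),\Q_p)\to H^m(X,\Q_p)$ is zero for all $m\geq2$. For other structure groups it has the following consequence.

\begin{thmx}\label{thm:lie}
Let $X$ be as in Theorem \ref{thm:main}, and let $G$ be a compact $p$-adic Lie group with semisimple Lie algebra. For every continuous homomorphism $\pi_1(X)\to G$ and every $m>0$, the map $H^m(G,\Q_p)\to H^m(X,\Q_p)$ is zero.
\end{thmx}

The same method applies to proper rigid-analytic spaces with good reduction, which need not be algebraic (Theorem \ref{thm:rigid}). On the other hand, the one case excluded from Theorem \ref{thm:main} is a true exception.

\begin{thmx}\label{thm:example}
For every prime $p$ there are a smooth connected quasi-projective variety $X$ over $\overline\F_p$ and a continuous representation $\rho:\pi_1(X)\to\GL_n(\Z_p)$, for some $n$, with $\ell_2(\rho)\neq0$.
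\end{thmx}

\subsection{Main structural results}
\subsubsection{The complex setting}
The essential point in Theorem \ref{thm:reznikov} is the vanishing of the volume classes, that is, the imaginary parts of the $\widehat c_i$. One proof of it has three steps.

\emph{Step 1. (Rigidity)} For $i\geq2$ the classes are constant in connected families of representations \cite{CS}.

\emph{Step 2. (Symmetry)} Using Simpson's $\C^\times$-action, one deforms any representation to one underlying a variation of Hodge structure \cite{Simpson}.

\emph{Step 3. (Hodge theory)} Such a representation takes values in some $U(a,b)$, and the volume classes vanish on this group.

\subsubsection{The $p$-adic setting}
We use the Galois group of a finitely generated field of definition of $X$ in place of $\C^\times$. If $\rho$ itself descends to such a field, then its classes are Galois invariant, and they vanish for reasons of weight. Most $\rho$ do not descend. Rather than deform $\rho$ to a local system that does, we show that the Galois orbit of the \emph{class} is finite even when that of $\rho$ is not.

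\emph{Step 1. (Rigidity)} We define the classes by a cocycle that makes sense over any Banach algebra, and show that its derivative is an explicit coboundary (Proposition \ref{prop:variation}). The cocycle converges only on a congruence subgroup. This costs nothing, since we are free to replace $X$ by a finite \'etale cover, and it is the reason that small primes cause no trouble.

\emph{Step 2. (Finiteness)} Representations into a fixed congruence subgroup are parametrized by an affinoid algebra. By Step 1 the classes are functions on it with vanishing derivative. We obtain:

\begin{thmx}[Finiteness]\label{thm:finite}
Let $X$ be a connected noetherian scheme, or a connected proper rigid-analytic space, such that $H^j(X,\F_p)$ is finite for all $j$. Fix $E$, $n$, and $i\geq2$. As $\rho$ ranges over the continuous homomorphisms
\[
\pi_1(X)\longrightarrow 1+p^2M_n(\mathscr O_E),
\]
the class $\ell_i(\rho)$ takes only finitely many values in $H^{2i-1}(X,E)$.
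\end{thmx}

\emph{Step 3. (Weights)} This finite set is stable under the Galois group. By the Weil conjectures, a class of positive degree with finite Galois orbit is zero when $X$ is as in Theorem \ref{thm:main}.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|p{0.44\textwidth}|p{0.44\textwidth}|}
\hline
\textbf{Complex local systems}&\textbf{$p$-adic local systems}\\ \hline
Volume classes&The classes $\ell_i$\\ \hline
Representation variety&The affinoid of Construction \ref{con:universal}\\ \hline
Rigidity of Chern--Simons classes&Proposition \ref{prop:variation}\\ \hline
The $\C^\times$-action&The Galois action\\ \hline
Deformation to a fixed point&Theorem \ref{thm:finite}\\ \hline
Vanishing on $U(a,b)$&Absence of weight zero (Proposition \ref{prop:weights})\\ \hline
\end{tabular}
\caption{The two arguments compared}
\end{table}

\subsection{Questions}
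Theorem \ref{thm:finite} applies to singular varieties, but their cohomology can have weight zero. The classes are in fact non-zero on certain unions of linear spaces (Proposition \ref{prop:singular}). These examples are far from normal.

\begin{question}
In positive characteristic, does Theorem \ref{thm:main} hold for normal varieties?
\end{question}

Our argument for rigid spaces also depends on weights.

\begin{question}
Does Theorem \ref{thm:rigid} hold for smooth proper rigid spaces having a formal model whose special fiber is projective, but possibly singular?
\end{question}

\subsection{Related works}
The closest work is that of Pan and Petrov, reported in \cite{PP}. The class $\ell_2$ was studied earlier by Pappas \cite{Pappas}, who also considers it over deformation rings. On the complex side, Iyer and Simpson \cite{IS} treat canonical extensions of flat bundles on quasi-projective varieties.

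The cocycle of \S\ref{sec:classes} is not new. It is Hamida's formula for Karoubi's $p$-adic regulator \cite{Hamida}, which Tamme \cite{Tamme} compared with the $p$-adic Borel regulator of Huber and Kings \cite{HK}. Proposition \ref{prop:variation} is a $p$-adic form of the classical rigidity of secondary classes \cite{CS}. The use of a Galois action to force the vanishing of characteristic classes goes back to Grothendieck's work on Chern classes of flat bundles \cite{Grothendieck}. In \S\ref{sec:example} we use the familiar device of modeling a simplicial complex by a union of linear spaces, as in \cite{KK}, and an affine bundle in the spirit of Jouanolou's trick.

\subsection{Outline}
In \S\ref{sec:classes} we construct the classes and compare them with Lie algebra cohomology. In \S\ref{sec:rigidity} we prove rigidity and Theorem \ref{thm:finite}. The vanishing theorems are deduced in \S\ref{sec:vanishing}. Theorem \ref{thm:example} is proved in \S\ref{sec:example}, which depends only on \S\ref{sec:classes}.

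\section{Characteristic classes of $p$-adic local systems}\label{sec:classes}

In this section we write down cocycles for the classes $\ell_i$. Throughout, $|p|=p^{-1}$, and cohomology of profinite groups is continuous cohomology. Cohomology of schemes and rigid spaces is \'etale cohomology, with
\[
H^m(X,\Z_p)=\varprojlim_N H^m(X,\Z/p^N),\qquad H^m(X,E)=H^m(X,\Z_p)\otimes_{\Z_p}E.
\]
Pullback to a finite \'etale cover is injective on $H^m(X,E)$, by the trace map.

\subsection{Integration over simplices}
Let $A$ be a commutative Banach $\Q_p$-algebra, with an ultrametric submultiplicative norm and $\|1\|\leq1$. Give matrices the maximum norm, and set
\[
U_n(A)=\{g\in M_n(A):\|g-1\|\leq p^{-2}\}.
\]
This is a subgroup of $\GL_n(A)$. In particular $U_n(E)=1+p^2M_n(\mathscr O_E)$, which is a pro-$p$ group.

Let $R_m(A)$ be the Banach algebra of series $\sum a_\alpha t^\alpha$ in $t_1,\dots,t_m$ with $\|a_\alpha\|p^{|\alpha|}\to0$, normed by $\max\|a_\alpha\|p^{|\alpha|}$. Put $t_0=1-t_1-\dots-t_m$. By a \emph{form on $\Delta^m$} we mean an element of the exterior algebra over $R_m(A)$ on $dt_1,\dots,dt_m$. The differential $d$ is bounded. Restriction to a face of $\Delta^m$ is bounded too, because it replaces each $t_j$ by an element of norm at most $p$. Define
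\[
\int_{\Delta^m}t^\alpha\,dt_1\cdots dt_m=\frac{\alpha_1!\cdots\alpha_m!}{(|\alpha|+m)!}.
\]
The right side has $p$-adic absolute value at most $p^{|\alpha|+m}$. So the integral extends to an $A$-linear map of norm at most $p^m$ on forms of top degree. Stokes' formula holds for polynomial forms, and therefore for all forms by continuity.

\subsection{The cocycle}
Fix $i\geq1$ and put $m=2i-1$.

\begin{construction}\label{con:cocycle}
For $g_0,\dots,g_r\in U_n(A)$, let $\nu=\sum_j t_jg_j\in M_n(R_r(A))$. Since
\[
\nu-1=(g_0-1)+\sum_{j\geq1}t_j(g_j-g_0)
\]
has norm at most $p^{-1}$, the matrix $\nu$ is invertible and $\|\nu^{-1}\|\leq1$. Set
\[
\omega=\omega(g_0,\dots,g_r)=\nu^{-1}d\nu.
\]
The restriction of $\omega$ to the face $t_j=0$ is obtained by omitting $g_j$. Taking $r=m$, define
\[
c(g_0,\dots,g_m)=\int_{\Delta^m}\tr(\omega^m)\in A.
\]
\end{construction}

The function $c$ is continuous, and $\|c\|\leq p^m\cdot p^{-2m}\leq1$. It commutes with contractive homomorphisms of Banach algebras. From $d\omega=-\omega^2$ we get
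\begin{equation}\label{eq:mc}
d(\omega^a)=-\omega^{a+1}\qquad\text{for $a$ odd}.
\end{equation}

\begin{lemma}\label{lem:cocycle}
The function $c$ has the following properties.
\begin{enumerate}
\item If $g,h\in\GL_n(A)$, and all the $g_j$ and $gg_jh$ lie in $U_n(A)$, then $c(gg_0h,\dots,gg_mh)=c(g_0,\dots,g_m)$.
\item $\sum_{j=0}^{m+1}(-1)^jc(g_0,\dots,\widehat g_j,\dots,g_{m+1})=0$.
\end{enumerate}
Thus $c$ is a homogeneous $m$-cocycle on $U_n(A)$ with values in the trivial module $A$.
\end{lemma}

\begin{proof}
The substitution in (1) replaces $\nu$ by $g\nu h$ and $\omega$ by $h^{-1}\omega h$. For (2), moving one factor of $\omega$ around the trace shows that $\tr(\omega^{m+1})=-\tr(\omega^{m+1})$. Hence $\tr(\omega^m)$ is closed by \eqref{eq:mc}. Now apply Stokes' formula on $\Delta^{m+1}$.
\end{proof}

\begin{definition}\label{def:classes}
Let $\Pi$ be a profinite group and $\rho:\Pi\to\GL_n(E)$ a continuous representation. Choose an open normal subgroup $\Pi'$ with $\rho(\Pi')\subset U_n(E)$. By Lemma \ref{lem:cocycle}(1), the class of $\rho^*c$ in $H^m(\Pi',E)$ is invariant under $\Pi/\Pi'$. It is therefore the restriction of a unique class
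\[
\ell_i(\rho)\in H^{2i-1}(\Pi,E).
\]
This class is independent of $\Pi'$ and of the choice of basis. When $\Pi=\pi_1(X)$, we use the same symbol for its image in $H^{2i-1}(X,E)$.
\end{definition}

\subsection{Comparison with Lie algebra cohomology}\label{subsec:lazard}
Let $G$ be a compact $p$-adic Lie group with Lie algebra $\mathfrak g$. Lazard \cite[Chapter V]{Lazard} constructs a natural isomorphism of graded algebras
\begin{equation}\label{eq:lazard}
H^*(G,E)\simeq H^*(\mathfrak g,E)^G.
\end{equation}
On locally analytic cocycles it is given by differentiating once in each variable at the identity and antisymmetrizing \cite[\S4]{HK}. For a representation $r$ of $\mathfrak g$ over $E$, let $\alpha_i(r)\in H^m(\mathfrak g,E)$ be the class of
\[
(x_1,\dots,x_m)\longmapsto\sum_{\sigma\in S_m}\sgn(\sigma)\tr\bigl(r(x_{\sigma(1)})\cdots r(x_{\sigma(m)})\bigr).
\]

\begin{proposition}[cf.\ \cite{Tamme}]\label{prop:lazard}
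For a continuous representation $\rho:G\to\GL_n(E)$, the isomorphism \eqref{eq:lazard} sends $\ell_i(\rho)$ to a non-zero rational multiple of $\alpha_i(d\rho)$.
\end{proposition}

\begin{proof}
The power series $c(1,1+y_1,\dots,1+y_m)$ has no terms of degree less than $m$, and its term of degree $m$ is
\[
\frac1{m!}\sum_\sigma\sgn(\sigma)\tr(y_{\sigma(1)}\cdots y_{\sigma(m)}).
\]
In passing to inhomogeneous cochains one substitutes $y_j=x_1+\dots+x_j$ to first order. This does not change an alternating multilinear form.
\end{proof}

The algebra $H^*(\mathfrak{gl}_n,\Q_p)$ is the exterior algebra on the primitive classes $\alpha_1,\dots,\alpha_n$ of the standard representation. So for $E=\Q_p$, Definition \ref{def:classes} gives the classes of the introduction up to non-zero scalars.

\section{Rigidity and finiteness}\label{sec:rigidity}

In this section we prove Theorem \ref{thm:finite}. From now on $i\geq2$, so that $m=2i-1\geq3$.

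\subsection{The variation formula}

\begin{proposition}[Rigidity]\label{prop:variation}
Let $\delta:A\to A$ be a bounded $\Q_p$-linear derivation. Then $\delta\circ c$ is the coboundary of a continuous homogeneous cochain on $U_n(A)$, namely
\[
b(g_0,\dots,g_{m-1})=-m\int_{\Delta^{m-1}}\tr(\delta\omega\cdot\omega^{m-2}).
\]
\end{proposition}

\begin{proof}
Let $\delta$ act on forms through their coefficients. It commutes with $d$, with restriction to faces, and with integration. The form $\omega$ is unchanged when all the $g_j$ are multiplied on the left by one element of $U_n(A)$. The same is then true of $\delta\omega$, so $b$ is a homogeneous cochain. It is clearly continuous.

On $\Delta^m$, put $\tau=\tr(\delta\omega\cdot\omega^{m-1})$. As $m$ is odd, the trace of a product of $m$ matrix-valued $1$-forms is invariant under cyclic permutations. Hence $\delta\tr(\omega^m)=m\tau$. We also have $d(\delta\omega)=-\delta\omega\cdot\omega-\omega\cdot\delta\omega$. Since $m-2$ is odd and positive, \eqref{eq:mc} gives
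\[
d\tr(\delta\omega\cdot\omega^{m-2})
=\tr\bigl(d(\delta\omega)\cdot\omega^{m-2}\bigr)-\tr\bigl(\delta\omega\cdot d(\omega^{m-2})\bigr)
=-2\tau+\tau=-\tau.
\]
Therefore $\delta\tr(\omega^m)=-m\,d\tr(\delta\omega\cdot\omega^{m-2})$, and Stokes' formula finishes the proof.
\end{proof}

We will combine this with a standard fact about affinoid algebras, for which our reference is \cite{BGR}.

\begin{lemma}\label{lem:algebraic}
Let $B$ be an $E$-affinoid domain. If $f\in B$ is killed by every bounded $E$-linear derivation $B\to B$, then $f$ is algebraic over $E$.
\end{lemma}

\begin{proof}
By Noether normalization, $B$ is finite over a Tate subalgebra $T_d=E\langle w_1,\dots,w_d\rangle$. Each $\partial_j=\partial/\partial w_j$ extends to the finite separable extension $\Frac B$ of $\Frac T_d$. Choose generators $b_1,\dots,b_e$ of the $T_d$-module $B$, and a non-zero $s\in T_d$ with $s\,\partial_jb_l\in B$ for all $j,l$. For $a_l\in T_d$ we have
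\[
s\,\partial_j\Bigl(\sum_l a_lb_l\Bigr)=\sum_l\bigl(s(\partial_ja_l)b_l+a_l\,s\,\partial_jb_l\bigr).
\]
So $s\partial_j$ preserves $B$. It is bounded, by the open mapping theorem for $T_d^e\to B$. It follows that $\partial_jf=0$ for all $j$.

As $T_d$ is normal, the monic minimal polynomial of $f$ over $\Frac T_d$ has coefficients in $T_d$. Applying $\partial_j$ to the equation of $f$ gives an equation of smaller degree, which must be trivial. Thus the coefficients are killed by all the $\partial_j$, and so lie in $E$.
\end{proof}

\subsection{Cycles as measures}
Let $X$ be as in Theorem \ref{thm:finite}, and let $\Pi$ be the maximal pro-$p$ quotient of $\pi_1(X)$. Since $\Hom(\Pi,\F_p)=H^1(X,\F_p)$ is finite, $\Pi$ is topologically finitely generated. The finiteness hypothesis also implies that each $H^j(X,\Z_p)$ is finitely generated and each $H^j(X,\Q_p/\Z_p)$ is cofinitely generated.

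We regard homogeneous $m$-cochains on $\Pi$ as functions on the profinite set $\Pi\backslash\Pi^{m+1}$. A $\Z_p$-valued measure on this set integrates continuous functions with values in any $\Q_p$-Banach space, compatibly with bounded linear maps.

\begin{lemma}\label{lem:measures}
There are finitely many $\Z_p$-valued measures $\mu_1,\dots,\mu_u$ on $\Pi\backslash\Pi^{m+1}$ with the following properties.
\begin{enumerate}
\item Each $\mu_a$ kills the coboundary of every continuous cochain with values in a Banach space.
\item The image in $H^m(X,E)$ of a continuous $E$-valued cocycle $f$ on $\Pi$ is determined by the numbers $\int f\,d\mu_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H_m=\Hom(H^m(X,\Q_p/\Z_p),\Q_p/\Z_p)$. A class $x\in H^m(X,\Z_p)$ gives classes $x/p^N\in H^m(X,\Q_p/\Z_p)$. For $z\in H_m$, define $\langle x,z\rangle\in\Z_p$ by requiring $z(x/p^N)=\langle x,z\rangle/p^N$ for all $N$.

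Suppose that $\langle x,z\rangle=0$ for all $z$. Then $x\bmod p^N$ lies in the kernel of $H^m(X,\Z/p^N)\to H^m(X,\Q_p/\Z_p)$. This kernel is $H^{m-1}(X,\Q_p/\Z_p)/p^N$, whose order is bounded independently of $N$. So $x$ is torsion. We may therefore choose $z_1,\dots,z_u\in H_m$ which separate the points of $H^m(X,\Q_p)$, and hence those of $H^m(X,E)$.

Each $z_a$ gives a homomorphism to $\Q_p/\Z_p$ from the group of locally constant $\Q_p/\Z_p$-valued $m$-cocycles on $\Pi$, and this homomorphism kills coboundaries. As $\Q_p/\Z_p$ is divisible, it extends to all locally constant $m$-cochains. Such an extension is the same thing as a $\Z_p$-valued measure $\mu_a$. Property (1) holds for locally constant cochains by construction, and in general by uniform approximation. For a continuous $\Z_p$-valued cocycle $f$ with image $x\in H^m(X,\Z_p)$, we have $\int f\,d\mu_a=\langle x,z_a\rangle$. This gives (2).
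\end{proof}

\subsection{Proof of finiteness}

\begin{construction}\label{con:universal}
Choose a surjection onto $\Pi$ from a free pro-$p$ group $F$ with generators $\gamma_1,\dots,\gamma_r$. Let $T$ be the Tate algebra over $E$ in the entries of $r$ matrices $Z_1,\dots,Z_r$ of size $n$, with the Gauss norm, and let $T^\circ$ be its unit ball.

For $N\geq2$, the quotient of $U_n(T)$ by $1+p^NM_n(T^\circ)$ is nilpotent of $p$-power exponent. Its finitely generated subgroups are thus finite $p$-groups. Consequently $\gamma_j\mapsto1+p^2Z_j$ extends to a continuous homomorphism
\[
\rho_T:F\longrightarrow U_n(T).
\]
Let $I\subset T$ be the ideal generated by the entries of $\rho_T(w)-1$ for $w\in\ker(F\to\Pi)$. Since $T$ is noetherian, there are finitely many primes $\mathfrak p$ minimal over $I$. For each of them, give $B=T/\mathfrak p$ the residue norm. Then $\rho_T$ induces a continuous homomorphism $\rho_B:\Pi\to U_n(B)$.

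Any continuous $\rho:\Pi\to U_n(E)$ defines a contractive map $x:T\to E$, by $Z_j\mapsto p^{-2}(\rho(\gamma_j)-1)$. This map kills $I$, so it factors through one of the rings $B$, and then $\rho=x\circ\rho_B$.
\end{construction}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Every representation in the statement factors through $\Pi$. For each of the finitely many rings $B$ in Construction \ref{con:universal} and each measure in Lemma \ref{lem:measures}, set
\[
f_{B,a}=\int\rho_B^*c\;d\mu_a\in B.
\]
If $\delta$ is a bounded $E$-linear derivation of $B$, then
\[
\delta f_{B,a}=\int\rho_B^*(\delta\circ c)\,d\mu_a=0
\]
by Proposition \ref{prop:variation} and Lemma \ref{lem:measures}(1). By Lemma \ref{lem:algebraic}, $f_{B,a}$ is a root of a non-zero polynomial $P_{B,a}$ with coefficients in $E$.

Now write $\rho=x\circ\rho_B$. Then $\int\rho^*c\,d\mu_a=x(f_{B,a})$ is a root of $P_{B,a}$. So the tuple $(\int\rho^*c\,d\mu_a)_a$ lies in a finite set independent of $\rho$. By Lemma \ref{lem:measures}(2), this tuple determines $\ell_i(\rho)$.
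\end{proof}

\section{Vanishing of characteristic classes}\label{sec:vanishing}

In this section we combine Theorem \ref{thm:finite} with the Galois action.

\subsection{Weights}
We use two forms of the Weil conjectures. Let $Y$ be a smooth variety over $\F_q$, and consider the eigenvalues of geometric Frobenius on $H^m(Y_{\overline\F_q},\Q_p)$.

\begin{enumerate}
\item If $p\nmid q$, they are algebraic numbers all of whose complex absolute values are at least $q^{m/2}$ \cite[Corollaire 3.3.5]{WeilII}.
\item If $p\mid q$ and $Y$ is proper, they are the Frobenius eigenvalues on the slope zero part of $H^m_{\mathrm{crys}}(Y)[1/p]$ \cite[II.5]{Illusie}. All Frobenius eigenvalues on $H^m_{\mathrm{crys}}(Y)[1/p]$ have complex absolute value $q^{m/2}$, by \cite{KM} in the projective case and \cite{CLS} in general.
\end{enumerate}
In both cases no eigenvalue is a root of unity if $m>0$.

\begin{proposition}\label{prop:weights}
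Let $k_0$ be a finitely generated field and $X_0$ a smooth variety over $k_0$, proper if $\operatorname{char}k_0=p$. For $m>0$, a class in $H^m(X_{0,\overline k_0},E)$ with finite orbit under $\Aut(\overline k_0/k_0)$ is zero.
\end{proposition}

\begin{proof}
Spread $X_0$ out to a smooth morphism $f:\mathscr X\to S$, where $S$ is integral, normal, and of finite type over $\Z$, with function field $k_0$. We arrange that $p$ is invertible on $S$ if $\operatorname{char}k_0\neq p$, and that $f$ is proper otherwise.

After shrinking $S$, the sheaves $R^jf_*\F_p$ are lisse and their formation commutes with base change. In the first case this is generic base change \cite[Th.\ finitude, 1.9]{SGA45}. In the second it follows from the constructibility and base change theorems for proper maps. By d\'evissage the same holds, over the same $S$, for all the sheaves $R^jf_*\Z/p^N$.

Hence the Galois action on $H^m(X_{0,\overline k_0},E)$ factors through its quotient $\pi_1(S)$. For a closed point $s\in S$, this representation is isomorphic to $H^m(\mathscr X_{\overline s},E)$, compatibly with Frobenius at $s$. A class with finite orbit is fixed by a power of this Frobenius, and so is zero.
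\end{proof}

\subsection{Algebraic varieties}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may replace $X$ by a connected finite \'etale cover, and so assume that $\rho$ takes values in $U_n(E)$. The groups $H^j(X,\F_p)$ are finite, because $p$ is invertible in $k$ or $X$ is proper. By Theorem \ref{thm:finite}, the classes $\ell_i$ of all $U_n(E)$-torsors on $X$ form a finite set $\mathscr S\subset H^{2i-1}(X,E)$. Since the classes commute with pullback, $\mathscr S$ is stable under every automorphism of the scheme $X$, whether or not it is $k$-linear.

Write $X=X_0\times_{k_0}k$ with $k_0\subset k$ finitely generated, and let $\overline k_0$ be the algebraic closure of $k_0$ in $k$. The group $\Aut(k/k_0)$ acts on the scheme $X$, so the orbit of $\ell_i(\rho)$ under it is finite. The map
\[
H^{2i-1}(X_{0,\overline k_0},E)\longrightarrow H^{2i-1}(X,E)
\]
is an isomorphism, by smooth base change if $p$ is invertible and by proper base change otherwise. It is equivariant for the surjection $\Aut(k/k_0)\to\Aut(\overline k_0/k_0)$. Proposition \ref{prop:weights} now shows that $\ell_i(\rho)=0$.
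\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lie}]
Choose a finite extension $E/\Q_p$ that splits $\mathfrak g$. The algebra $H^*(\mathfrak g,E)$ is generated by its primitive elements, and these are the transgressions of invariant polynomials \cite[Chapters V--VI]{GHV}. The invariant polynomials are spanned by the functions $x\mapsto\tr(r(x)^i)$, where $r$ is a finite-dimensional representation \cite[VIII, \S8, no.~3]{Bourbaki}. The transgression of such a function is a multiple of $\alpha_i(r)$, and $\alpha_1(r)=0$ because $\mathfrak g$ is semisimple. So $H^*(\mathfrak g,E)$ is generated by finitely many classes $\alpha_i(r)$ with $i\geq2$.

The finitely many $r$ involved integrate to representations $\rho_r$ of an open subgroup $G'\subset G$. By \eqref{eq:lazard} and Proposition \ref{prop:lazard}, every class of positive degree on $G$ restricts on $G'$ to a polynomial without constant term in the $\ell_i(\rho_r)$, $i\geq2$. Let $X'\to X$ be the finite \'etale cover given by the preimage of $G'$ in $\pi_1(X)$. By Theorem \ref{thm:main} the class vanishes on $X'$, and hence on $X$.
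\end{proof}

\subsection{Rigid spaces with good reduction}

\begin{theorem}\label{thm:rigid}
Let $K/\Q_p$ be finite, and let $\mathfrak X$ be a smooth proper formal scheme over $\mathscr O_K$ whose generic fiber $X$ over $\C_p$ is connected. Then $\ell_i(\rho)=0$ for every continuous $\rho:\pi_1(X)\to\GL_n(E)$ and every $i\geq2$.
\end{theorem}

\begin{proof}
Choose a connected finite \'etale cover $X'\to X$ on which $\rho$ takes values in $U_n(E)$. Since $X$ is quasi-compact and separated, this cover descends to a finite extension of $K$ \cite[Proposition 5.4.53]{GR}, and we replace $K$ by that extension. The groups $H^j(X',\F_p)$ are finite \cite[Theorem 1.1]{Scholze}. As before, Theorem \ref{thm:finite} shows that the pullback of $\ell_i(\rho)$ to $X'$ has finite orbit under $\Gal(\overline K/K)$. So does $\ell_i(\rho)$, and after enlarging $K$ again it is invariant.

The representation $H^m(X,\Q_p)$ is crystalline, and its Frobenius module is the rational crystalline cohomology of the special fiber of $\mathfrak X$ \cite[Theorem 1.1]{BMS}. A non-zero invariant class would therefore give a non-zero Frobenius-invariant class in that cohomology. For $m>0$ this contradicts the purity recalled in (2) above.
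\end{proof}

\section{Non-proper varieties in characteristic $p$}\label{sec:example}

In this section we prove Theorem \ref{thm:example}. Put $k=\overline\F_p$. We first find a non-zero class on a singular projective scheme $Y$. We then embed $Y$ in a smooth variety to which all of its pro-$p$ covers extend.

\subsection{A singular example}

\begin{lemma}\label{lem:complex}
For some $n$, there are a finite connected simplicial complex $\Sigma$ and a homomorphism $\pi_1(|\Sigma|)\to U_n(\Q_p)$ such that the pullback of the $3$-cocycle $c$ is non-torsion in $H^3(|\Sigma|,\Z_p)$.
\end{lemma}

\begin{proof}
By the main theorem of \cite{HK} and Proposition \ref{prop:lazard}, evaluation of $\ell_2$ on the Hurewicz image of $K_3(\Z_p)$ agrees, up to a non-zero scalar and the Bloch--Kato exponential, with the \'etale regulator
\[
K_3(\Z_p)\longrightarrow H^1(\Q_p,\Q_p(2)).
\]
We check that this map is non-zero. By \cite{Levine,MS} there are exact sequences
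\[
0\to K_3^{\mathrm{ind}}(\Q_p)/p^N\to H^1(\Q_p,\Z/p^N(2))\to K_2(\Q_p)[p^N]\to0.
\]
The torsion subgroup of $K_2(\Q_p)$ is finite \cite{Merkurjev}, and $H^1(\Q_p,\Z_p(2))$ has rank one. So the regulator is non-zero on $K_3(\Q_p)$. Finally, $K_3(\Z_p)\to K_3(\Q_p)$ is onto because $K_2(\F_p)=0$.

Thus for some $n$, the class $\ell_2$ is non-zero on an integral $3$-cycle of the discrete group $\GL_n(\Z_p)$. By transfer, the same holds for the finite index subgroup $U_n(\Q_p)$. Any homology class of a discrete group comes from a finite connected simplicial complex mapping to its classifying space.
\end{proof}

Label the vertices of $\Sigma$ by $0,\dots,r$. Let $Y\subset\mathbb P^r_k$ be the union of the coordinate subspaces spanned by the simplices of $\Sigma$.

\begin{proposition}\label{prop:singular}
There is a $U_n(\Q_p)$-torsor on $Y$ whose class $\ell_2$ is non-zero in $H^3(Y,\Q_p)$.
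\end{proposition}

\begin{proof}
Let $P$ be the set of simplices of $\Sigma$, with the topology whose closed sets are the subcomplexes. Sending a point to the set of its non-zero coordinates gives continuous maps $|\Sigma|\to P\leftarrow Y$. The torsor on $|\Sigma|$ given by Lemma \ref{lem:complex} is trivial on the open stars of the vertices, with constant transition functions. The same transition functions define a torsor on $P$, which we pull back to $Y$. Its class in $\varprojlim H^3(P,\Z/p^N)$ is non-torsion, since this is so on $|\Sigma|$. It remains to see that
\[
H^*(P,\Z/p^N)\longrightarrow H^*(Y,\Z/p^N)
\]
is an isomorphism.

We prove this for all finite complexes, by induction on the number of simplices. If $\Sigma$ is a full simplex, then $P$ is irreducible and $Y$ is a projective space. Neither has higher cohomology with these coefficients; for $Y$ this follows from the Artin--Schreier sequence. Any other non-empty $\Sigma$ is a union of two proper subcomplexes, and we conclude by the Mayer--Vietoris sequences for the corresponding closed covers of $P$ and $Y$.
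\end{proof}

\subsection{Extending pro-$p$ covers}

\begin{proposition}\label{prop:extend}
Let $Y\subset\mathbb P^r_k$ be a non-empty reduced closed subscheme. There is a closed embedding of $Y$ in a smooth connected quasi-projective variety $X$ such that, for every $n$, every $U_n(\Q_p)$-torsor on $Y$ extends to $X$.
\end{proposition}

\begin{proof}
\emph{Step 1. Construction of $X$.} Choose forms $f_1,\dots,f_J$ of a common degree $e$ whose zero set is $Y$. Let $V$ be the total space of $\mathscr O(-1)^{\oplus(r+1)J}$ over $\mathbb P^r$. Its points are pairs $(x,s)$, with $x=(x_0,\dots,x_r)\neq0$ and $s=(s_{vj})$ for $0\leq v\leq r$ and $1\leq j\leq J$, modulo $(x,s)\sim(\lambda x,\lambda^{-1}s)$. Define $X\subset V$ by
\[
f_j(x)=\sum_{v=0}^r x_v^{e+1}s_{vj},\qquad j=1,\dots,J.
\]
Where $x_v\neq0$, these equations can be solved for $s_{v1},\dots,s_{vJ}$. So $X$ is a bundle of affine spaces over $\mathbb P^r$, and is smooth and connected.

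The functions $x_ws_{vj}$ define a map $\pi:X\to S$ to an affine space $S$. Together with the projection to $\mathbb P^r$, it embeds $X$ as a closed subscheme of $\mathbb P^r\times S$. Hence $X$ is quasi-projective and $\pi$ is proper. The reduced fiber over $0$ is the locus $s=0$ in $X$, which is $Y$. Every other geometric fiber has at most one point.

\emph{Step 2. Cohomology.} By proper base change, for $b\geq1$ the sheaf $R^b\pi_*\F_p$ is supported at $0$, with stalk $H^b(Y,\F_p)$. On a noetherian affine scheme of characteristic $p$, every $p$-torsion sheaf has vanishing cohomology in degrees at least $2$ \cite[X, Th\'eor\`eme 5.1]{SGA4}. Thus $H^2(S,\pi_*\F_p)=0$ and $H^1(S,R^1\pi_*\F_p)=0$. The Leray spectral sequence shows that
\[
H^1(X,\F_p)\to H^1(Y,\F_p)\ \text{ is surjective},\qquad
H^2(X,\F_p)\to H^2(Y,\F_p)\ \text{ is injective}.
\]

\emph{Step 3. Extension.} Write $U_n(\Q_p)=\varprojlim G_a$, where $G_0=1$ and each $G_{a+1}\to G_a$ is a central extension by $\F_p$. A torsor on $Y$ is a compatible system of $G_a$-torsors $Q_a$. Suppose that $Q_a$ has been extended to $X$. The obstruction to lifting this extension to $G_{a+1}$ lies in $H^2(X,\F_p)$ and vanishes on $Y$, so it is zero. The restriction of a lift to $Y$ differs from $Q_{a+1}$, as a lift of $Q_a$, by a class in $H^1(Y,\F_p)$. Twisting by a preimage of this class in $H^1(X,\F_p)$, we obtain an extension of $Q_{a+1}$ compatible with that of $Q_a$. Induction on $a$ completes the proof.
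\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Apply Proposition \ref{prop:extend} to the scheme $Y$ and the torsor of Proposition \ref{prop:singular}. We obtain a representation $\rho:\pi_1(X)\to U_n(\Q_p)\subset\GL_n(\Z_p)$. The restriction of $\ell_2(\rho)$ to $Y$ is non-zero, so $\ell_2(\rho)\neq0$.
\end{proof}

\end{document}
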